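\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem-nn}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[Group laws and Banach space geometry in Borel reducibility]{Group laws and Banach space geometry \\ as invariants of Borel reducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Slutsky, the orbit equivalence relation of a free Borel \(\R\)-flow is generated by a free action of any non-discrete non-compact Polish group. We construct orbit equivalence relations that behave in the opposite way. For each countable group \(\Gamma\) there is one, generated by a Polish group with the same laws as \(\Gamma\), that Borel reduces to an action of a Polish group \(H\) only if all laws of \(H\) hold in \(\Gamma\). Different varieties of groups therefore classify different equivalence relations. In particular, some nilpotent group with a two-sided invariant metric has a Borel orbit equivalence relation that no abelian Polish group classifies. We also prove an analog of Ribe's theorem: if all free flows of an infinite-dimensional Banach space \(A\) reduce to free flows of \(B\), then \(A\) is crudely finitely representable in \(B\).
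\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

How much of a group can be recovered from the partition of a space into its orbits? For Borel flows, very little. Orbit equivalence relations of \(\R^{d}\)-flows are essentially hyperfinite for all \(d\)~\cite{JKL}, so the dimension is lost. In his work on the Borel version of Katok's special representation theorem, Slutsky~\cite[Theorem~2.6]{Slutsky} showed that the orbits of a free \(\R\)-flow are also the orbits of a free action of any Polish group that is neither discrete nor compact. He contrasted this with countable groups, whose free measure-preserving actions detect amenability. In its general form, the question is which equivalence relations are \emph{classifiable} by a given Polish group \(H\), that is, Borel reducible to an orbit equivalence relation of \(H\).

Several properties of the topology and uniform structure of \(H\) are known to matter. Locally compact groups classify only essentially countable relations~\cite{Kechris92} (see~\cite{KMPZ} for partial converses), and Hjorth's turbulence~\cite{Hjorth} obstructs classification by non-archimedean groups. Lupini and Panagiotopoulos~\cite{LP} found a dynamical obstruction for groups with a complete left-invariant metric, and Allison and Panagiotopoulos~\cite{AP} found one for \emph{TSI} groups, those with a two-sided invariant metric.

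Algebraic properties have been more elusive, commutativity included. Countable abelian groups generate only hyperfinite relations~\cite{GJ}, and Hjorth asked whether every countable Borel equivalence relation classifiable by an abelian Polish group is hyperfinite. Allison~\cite{Allison} answered this negatively by showing that \(\ell_{1}\) classifies all treeable ones, and Frisch and Shinko have announced that treeability can be dropped. Abelian Polish groups are TSI. To our knowledge, no orbit equivalence relation of a TSI group has been shown to be beyond their reach.

This paper shows that Borel reducibility detects commutativity and, indeed, every group law. The basic example is easy to state. For a countable discrete group \(\Gamma\), declare two arrays \(x,y\in\Gamma^{\N\times\N}\) to be \(\I_{2}(\Gamma)\)-equivalent if
\[
\lim_{n\to\infty}\ \lim_{k\to\infty}\ y(n,k)\,x(n,k)^{-1}=1,
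\]
with the inner limit required to exist for every \(n\). This relation is generated by a free action of a TSI group with the same laws as \(\Gamma\). We prove that it is classifiable by an abelian Polish group only when \(\Gamma\) is abelian. A variant \(\I_{\omega}(\Gamma)\), with more deeply nested limits, is classifiable by a Polish group \(H\) only when \(\Gamma\) satisfies all the laws of \(H\). No assumption is made on the topology of \(H\) or on its action. It follows that one variety of groups classifies everything that another one does if and only if it contains it. Free actions retain more than laws: free flows of an infinite-dimensional Banach space determine the space up to crude finite representability.

The closest earlier results that we know of compare two members of a specific family of equivalence relations. Shani~\cite{Shani} extracted group homomorphisms from reductions between the jumps of Clemens and Coskey~\cite{CC}, and Ding and Zheng~\cite{DZ} did so for the quotients of \(G^{\N}\) by the convergent sequences. Dougherty and Hjorth~\cite{DH} and Ding~\cite{Ding} related reductions between \(\ell_{p}\)-type relations to H\"older embeddings. In our theorems the target action is arbitrary, or an arbitrary free one. As for the methods, abelian groups built along well-founded trees were used to produce actions of high complexity in~\cite{Solecki,HKL}. Lemma~\ref{lem:generic} is a form of Hjorth's orbit continuity lemma, and the back-and-forth argument of Section~\ref{sec:limits} is in the spirit of the Scott analysis.

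\subsection{Structure of the paper}

Section~\ref{sec:coset} sets up a class of coset equivalence relations and proves two Baire category lemmas about their reductions. One bounds a reduction from above along orbits, and the other bounds it from below. Section~\ref{sec:flows} applies these lemmas to free flows of Banach spaces (Theorem~\ref{thm:ribe}).

Section~\ref{sec:limits} introduces the relations \(\I_{L}(\Gamma)\) and contains the main technical step, Lemma~\ref{lem:equivariance}, which says that any reduction of \(\I_{\omega}(\Gamma)\) is approximately equivariant.

Section~\ref{sec:rigidity} draws the conclusions, first for free actions and then for arbitrary ones. The main result is Theorem~\ref{thm:laws}.

\section{Coset equivalence relations}
\label{sec:coset}

\subsection{Classifiability}

Given a Borel action of a Polish group \(H\) on a standard Borel space \(Y\), we write \(E_{H}^{Y}\) for its orbit equivalence relation. One may always assume that \(Y\) is Polish and the action is continuous~\cite[Theorem~5.2.1]{BK}, and we do so. A \textbf{Borel reduction} of an equivalence relation \(E\) on \(X\) to \(E_{H}^{Y}\) is a Borel map \(f:X\to Y\) such that \(xEx'\) if and only if \(f(x')\in Hf(x)\). If there is one for some \(Y\), then \(E\) is \textbf{classifiable} by \(H\). A Polish group is \textbf{TSI} if its identity has a basis of conjugation invariant neighborhoods, or equivalently, if it has a compatible two-sided invariant metric.

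We recall the induced action (see~\cite[Section~2.3]{BK}). Let \(G\) be a closed subgroup of \(H\) that acts on \(X\), and let \(R\) be a Borel transversal for \(H/G\). Then \(H\) acts on \(R\times X\) by \(h(r,x)=(r',gx)\), where \(hr=r'g\) with \(r'\in R\) and \(g\in G\). For any \(r\in R\), the map \(x\mapsto(r,x)\) reduces \(E_{G}^{X}\) to \(E_{H}^{R\times X}\). If the action of \(G\) is free, so is that of \(H\).

\subsection{The setting}
\label{sec:setting}

Let \(\Gamma\) be a countable group and let \(\Lambda=\bigsqcup_{n\in\N}\Lambda_{n}\) be a countable set partitioned into \textbf{rows}. We view \(X=\Gamma^{\Lambda}\) as a Polish group. A \textbf{cylinder} with \textbf{support} \(F\), where \(F\subseteq\Lambda\) is finite, is a set of the form \(\{x\in X: x|_{F}=x_{0}|_{F}\}\).

Let \(G\) be a subgroup of \(X\) that carries a Polish group topology for which the inclusion into \(X\) is continuous. It acts on \(X\) by left multiplication, freely and continuously, so \(E_{G}^{X}\) is Borel. For the rest of this section we fix a countable subgroup \(G_{0}\le G\) and a Borel reduction \(f:X\to Y\) of \(E_{G}^{X}\) to some \(E_{H}^{Y}\).

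\subsection{Generic continuity}

The next lemma is a variant of~\cite[Lemma~3.17]{Hjorth} and~\cite[Lemma~2.5]{LP}. We include a proof of the form that we need.

\begin{lemma}
\label{lem:generic}
There is a \(G_{0}\)-invariant dense \(G_{\delta}\) set \(C\subseteq X\) with the following properties.
\begin{enumerate}
\item\label{it:cont} The restriction \(f|_{C}\) is continuous.
\item\label{it:open} For any \(g\in G_{0}\) and any open \(O\subseteq H\), the set \(\{x\in C: f(gx)\in Of(x)\}\) is relatively open in \(C\).
\item\label{it:small} For any \(x\in C\) and any neighborhood \(W\) of \(1\) in \(H\), there are a cylinder \(U\ni x\) and a neighborhood \(V\) of \(1\) in \(G\) such that \(f(gx')\in Wf(x')\) for all \(x'\in U\cap C\) and \(g\in V\cap G_{0}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(V\) and \(W\) range over countable bases of open neighborhoods of the identity in \(G\) and \(H\). Put
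\[
R_{V,W}=\{x\in X: f(vx)\in Wf(x)\text{ for comeager many }v\in V\},\qquad R_{W}=\bigcup\nolimits_{V}R_{V,W}.
\]
These sets are analytic by~\cite[Theorem~29.22]{KechrisBook}.

We claim that \(R_{W}\) is comeager. Pick an open \(W'\ni1\) with \(W'W'^{-1}\subseteq W\) and fix \(x\in X\). As \(h\) runs over a countable dense subset of \(H\), the analytic sets \(B_{h}=\{g\in G: f(gx)\in W'hf(x)\}\) cover \(G\). Hence, for comeager many \(g\in G\), there are \(h\) and \(V\) such that \(g\in B_{h}\) and \(B_{h}\) is comeager in \(Vg\). For such \(g\) we have \(gx\in R_{V,W}\). By the Kuratowski--Ulam theorem, there is then a single \(g\) such that \(gx\in R_{W}\) for comeager many \(x\), and the claim follows.

A set with the Baire property agrees with an open set outside a meager set. We can therefore find a dense \(G_{\delta}\) set \(C\subseteq\bigcap_{W}R_{W}\) on which \(f\) is continuous and in which the following countably many analytic sets are relatively open: the sets \(R_{V,W}\), and the sets \(\{x: f(gx)\in Of(x)\}\) for \(g\in G_{0}\) and \(O\) in a countable base of \(H\). Intersecting the translates of \(C\) makes it \(G_{0}\)-invariant. Items~\eqref{it:cont} and~\eqref{it:open} now hold.

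For item~\eqref{it:small}, take a basic \(W_{1}\) with \(W_{1}^{-1}W_{1}\subseteq W\). Choose \(V\) and a cylinder \(U\ni x\) with \(U\cap C\subseteq R_{V,W_{1}}\). Let \(x'\in U\cap C\) and \(g\in V\cap G_{0}\). Since \(gx'\in C\), we have \(gx'\in R_{V',W_{1}}\) for some \(V'\), which can be shrunk so that \(V'g\subseteq V\). For comeager many \(v\in V'\), the point \(f(vgx')\) lies in both \(W_{1}f(gx')\) and \(W_{1}f(x')\). Thus \(f(gx')\in Wf(x')\).
\end{proof}

\subsection{Separation}

So far we have only used that \(f\) sends orbits into orbits. The fact that it keeps distinct orbits apart enters through a fusion argument.

\begin{definition}
Let \(D_{n}\subseteq G_{0}\) consist of elements that are trivial outside \(\Lambda_{n}\). The sequence \((D_{n})_{n}\) is \textbf{divergent} if, whenever \(n_{1}<n_{2}<\cdots\) and \(d_{k}\in D_{n_{k}}\), the product \(\prod_{k}d_{k}\in X\) does not belong to \(G\).
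\end{definition}

\begin{lemma}
\label{lem:separation}
Let \(C\) be as in Lemma~\ref{lem:generic} and let \((D_{n})_{n}\) be divergent. There are a non-empty open \(U_{*}\subseteq X\), a neighborhood \(W_{*}\) of \(1\) in \(H\), and \(n_{*}\in\N\) such that
\[
f(dx)\notin W_{*}f(x)\qquad\text{for all }x\in U_{*}\cap C,\ n\ge n_{*},\text{ and }d\in D_{n}.
\]
\end{lemma}

\begin{proof}
Suppose otherwise. Write \(C=\bigcap_{k\ge1}O_{k}\) with \(O_{k}\) open, and fix a complete metric on \(H\). We construct decreasing cylinders \(U_{k}\) whose supports increase to \(\Lambda\), open sets \(P_{k}\subseteq H\), integers \(n_{1}<n_{2}<\cdots\), and elements \(d_{k}\in D_{n_{k}}\). With \(z_{k}=d_{k}\cdots d_{1}\), they will satisfy
\begin{enumerate}[(i)]
\item \(f(z_{k}x)\in P_{k}f(x)\) for all \(x\in U_{k}\cap C\);
\item \(\overline{P_{k}}\subseteq P_{k-1}\) and \(\operatorname{diam}P_{k}\le1/k\);
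\item \(U_{k}\cup z_{k}U_{k}\subseteq O_{k}\);
\item \(\Lambda_{n_{k}}\) is disjoint from the support of \(U_{k-1}\).
\end{enumerate}
Start with \(U_{0}=X\), \(P_{0}=H\), and \(z_{0}=1\). At step \(k\), pick \(x_{1}\in U_{k-1}\cap C\) and \(h\in P_{k-1}\) with \(f(z_{k-1}x_{1})=hf(x_{1})\). Choose open sets \(P\ni h\) and \(W\ni1\) so that \(P_{k}=WP\) satisfies (ii). By Lemma~\ref{lem:generic}\eqref{it:open}, there is a non-empty open \(U'\subseteq U_{k-1}\) such that \(f(z_{k-1}x)\in Pf(x)\) for all \(x\in U'\cap C\).

The conclusion of the lemma fails for \(z_{k-1}U'\) and \(W\), no matter how large \(n_{*}\) is. We thus get \(n_{k}>n_{k-1}\) satisfying (iv), \(d_{k}\in D_{n_{k}}\), and \(x_{2}\in U'\cap C\) such that
\[
f(z_{k}x_{2})\in Wf(z_{k-1}x_{2})\subseteq P_{k}f(x_{2}).
\]
By Lemma~\ref{lem:generic}\eqref{it:open} again, (i) holds on a neighborhood of \(x_{2}\). Let \(U_{k}\) be a sufficiently small cylinder around \(x_{2}\). Item (iii) can be arranged because \(x_{2}\) and \(z_{k}x_{2}\) are in \(C\).

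Let \(x\) be the unique point of \(\bigcap_{k}U_{k}\) and let \(z=\prod_{k}d_{k}\). By (iv), \(zx\in z_{k}U_{k}\) for all \(k\), so \(x\) and \(zx\) belong to \(C\) by (iii). Write \(f(z_{k}x)=h_{k}f(x)\) with \(h_{k}\in P_{k}\). The elements \(h_{k}\) converge to some \(h_{\infty}\in H\), and continuity of \(f|_{C}\) gives \(f(zx)=h_{\infty}f(x)\). Since \(f\) is a reduction, \(z\in G\). This contradicts divergence.
\end{proof}

\section{Free flows of Banach spaces}
\label{sec:flows}

\subsection{Finite representability}

Banach spaces are real and separable. An \textbf{\(A\)-flow} is a Borel action of the additive group of a Banach space \(A\). We say that \(A\) is \textbf{crudely finitely representable} in \(B\) if there is a \(K\) such that every finite-dimensional subspace of \(A\) embeds linearly into \(B\) with distortion at most \(K\). Ribe~\cite{Ribe} proved that uniformly homeomorphic spaces are crudely finitely representable in each other. We will reach the same conclusion from a comparison of their flows.

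\begin{lemma}
\label{lem:fdd}
Suppose \(A\) is infinite-dimensional and is not crudely finitely representable in \(B\). There are finite-dimensional subspaces \(F_{n}\subseteq A\) and unit vectors \(e_{n,k}\in A\), \(n,k\in\N\), such that
\begin{enumerate}
\item \(F_{n}\) has no embedding into \(B\) of distortion at most \(n+1\);
\item the spaces \(F_{n}\) and \(\R e_{n,k}\), listed in a single sequence, form a Schauder decomposition of their closed span \(A_{0}\), and the projections onto them have norm at most \(4\).
\end{enumerate}
\end{lemma}

\begin{proof}
No closed subspace \(A'\subseteq A\) of finite codimension \(m\) is crudely finitely representable in \(B\). This is clear if \(\dim B<\infty\). Otherwise, \(m\) applications of Riesz's lemma extend an embedding of a finite-dimensional \(F\subseteq A'\) to an embedding of \(F\oplus\R^{m}\), and the distortion grows by a factor that depends only on \(m\). Since \(A\cong A'\oplus\R^{m}\), crude finite representability of \(A'\) would imply that of \(A\).

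By Mazur's lemma (see~\cite{AK}), for any finite-dimensional \(Z\subseteq A\) and \(\epsilon>0\) there is a closed subspace \(A'\) of finite codimension such that \(\norm{z}\le(1+\epsilon)\norm{z+a}\) for all \(z\in Z\) and \(a\in A'\). Choose the required spaces one at a time, each inside the subspace \(A'\) given by the span of the previous ones, with \(\prod_{i}(1+\epsilon_{i})\le2\).
\end{proof}

\subsection{Ribe's theorem for Borel flows}

\begin{theorem}
\label{thm:ribe}
Suppose \(A\) is infinite-dimensional and is not crudely finitely representable in \(B\). There is a free \(A\)-flow whose orbit equivalence relation is not Borel reducible to that of any free \(B\)-flow.
\end{theorem}

\begin{proof}
Take \(F_{n}\), \(e_{n,k}\), and \(A_{0}\) from Lemma~\ref{lem:fdd}. Let \(Q_{n}\) be a countable dense \(\mathbb{Q}\)-linear subspace of \(F_{n}\), and let \((\gamma_{n,k})_{k}\) list each element of \(Q_{n}\) infinitely often. Put \(X=\Z^{\N\times\N}\), with rows \(\Lambda_{n}=\{n\}\times\N\). Let \(G\) consist of those \(g\in X\) that are finitely supported in each row and for which there is a vector \(\iota(g)\in A_{0}\) with the components
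\[
2^{-n}g(n,k)\,e_{n,k}\in\R e_{n,k}\qquad\text{and}\qquad\sum\nolimits_{k}g(n,k)\,\gamma_{n,k}\in F_{n}.
\]
The map \(\iota:G\to A\) is an injective homomorphism, and \(\norm{\iota(g)}<2^{-n}/4\) forces \(g\) to vanish on \(\Lambda_{n}\). So if \(\iota(g_{i})\) converges, every row of \(g_{i}\) is eventually constant. It follows that \(\iota(G)\) is closed and that the topology it induces on \(G\) is as required in Section~\ref{sec:setting}. The induced \(A\)-flow is free, so it suffices to show that \(E_{G}^{X}\) does not reduce to a free \(B\)-flow.

Suppose \(f\) is such a reduction. Let \(G_{0}\) be the group of finitely supported elements of \(X\), and take \(C\) from Lemma~\ref{lem:generic}. Freeness defines \(c(g,x)\in B\) by \(f(g+x)=c(g,x)+f(x)\), and we have
\[
c(g+g',x)=c(g,g'+x)+c(g',x).
\]
By Lemma~\ref{lem:generic}\eqref{it:open}, \(c(g,\cdot)\) is continuous on \(C\) for each \(g\in G_{0}\).

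Let \(\mathbf{1}_{n,k}\in G_{0}\) be the indicator of \((n,k)\). The sets \(D_{n}=\{\mathbf{1}_{n,k}:\norm{\gamma_{n,k}}\ge1\}\) form a divergent sequence, because the components of a vector of \(A_{0}\) tend to zero. Lemma~\ref{lem:separation} and Lemma~\ref{lem:generic}\eqref{it:small} yield \(x\in C\), \(n_{*}\in\N\), and \(\epsilon,\delta>0\) such that
\begin{align}
\norm{c(g,x)}&\ge32\epsilon&&\text{if }g\in D_{n}\text{ and }n\ge n_{*},\label{eq:lower}\\
\norm{c(g,x)}&\le\epsilon&&\text{if }g\in G_{0}\text{ and }\norm{\iota(g)}\le\delta.\label{eq:upper}
\end{align}

Fix \(n\ge n_{*}\) so large that \(3\cdot2^{-n}\le\delta/2\) and \(n\ge3/\delta\). Note that \(\mathbf{1}_{n,k}+x\to x\) as \(k\to\infty\). We can therefore choose \(k_{1}<k_{2}<\cdots\) so that, with \(g_{i}=\mathbf{1}_{n,k_{i}}\) and \(\gamma_{i}=\gamma_{n,k_{i}}\), each element of \(Q_{n}\) occurs infinitely often among the \(\gamma_{i}\), and
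\[
\norm{c(g,g_{i}+x)-c(g,x)}\le2^{-i}\epsilon
\]
whenever \(g\) is a sum of distinct \(g_{j}\) with \(j<i\). Put \(b_{i}=c(g_{i},x)\). By the cocycle identity, \(c(\sum_{i\in J}g_{i},x)\) is within \(\epsilon\) of \(\sum_{i\in J}b_{i}\) for every finite set \(J\). Combining this with~\eqref{eq:upper}, we get
\begin{equation}
\label{eq:three}
\Bigl\|\sum\nolimits_{i\in J}b_{i}\Bigr\|\le2\epsilon\qquad\text{whenever }|J|\le3\text{ and }\Bigl\|\sum\nolimits_{i\in J}\gamma_{i}\Bigr\|\le\delta/2.
\end{equation}

For \(\gamma\in Q_{n}\), let \(\theta(\gamma)=b_{i}\), where \(i\) is the least index with \(\gamma_{i}=\gamma\). If \(\gamma_{i}=\gamma_{m}\), then applying~\eqref{eq:three} to \(\{i,j\}\) and \(\{m,j\}\), for a new index \(j\) with \(\gamma_{j}=-\gamma_{m}\), gives \(\norm{b_{i}-b_{m}}\le4\epsilon\). In the same way, \(\norm{b_{i}+b_{i'}-b_{m}}\le4\epsilon\) when \(i\ne i'\) and \(\gamma_{i}+\gamma_{i'}=\gamma_{m}\). Hence
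\[
\norm{\theta(\gamma)+\theta(\gamma')-\theta(\gamma+\gamma')}\le16\epsilon\qquad\text{for all }\gamma,\gamma'\in Q_{n}.
\]
By the argument of Hyers~\cite{Hyers}, the limit \(\Theta(\gamma)=\lim_{m}2^{-m}\theta(2^{m}\gamma)\) exists, is additive, and is within \(16\epsilon\) of \(\theta(\gamma)\). By~\eqref{eq:lower}, \(\norm{\Theta(\gamma)}\ge16\epsilon\) when \(\norm{\gamma}\ge1\). By~\eqref{eq:three}, \(\norm{\Theta(\gamma)}\le18\epsilon\) when \(\norm{\gamma}\le\delta/2\). Since \(\Theta\) is \(\mathbb{Q}\)-linear,
\[
16\epsilon\norm{\gamma}\le\norm{\Theta(\gamma)}\le36\epsilon\delta^{-1}\norm{\gamma}\qquad\text{for all }\gamma\in Q_{n}.
\]
Thus \(\Theta\) extends to a linear embedding of \(F_{n}\) into \(B\) of distortion less than \(3/\delta\le n\), contrary to the choice of \(F_{n}\).
\end{proof}

\begin{corollary}
A Banach space \(A\) is isomorphic to a Hilbert space if and only if the orbit equivalence relation of every free \(A\)-flow is Borel reducible to that of a free \(\ell_{2}\)-flow.
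\end{corollary}

\begin{proof}
One direction follows by inducing. The other follows from Theorem~\ref{thm:ribe} and the classical fact that a space crudely finitely representable in \(\ell_{2}\) is isomorphic to a Hilbert space (see~\cite{AK}).
\end{proof}

\section{Iterated limits}
\label{sec:limits}

The preceding proof used that the target action is free and that the target group is abelian. We now build relations for which neither assumption is needed.

\subsection{Trees and their groups}

For \(L\in\N\), let \(T_{L}\) be the tree of all sequences of natural numbers of length at most \(L\). Let \(T_{\omega}\) consist of the root \(\varnothing\) and all sequences \((n)^{\frown}s\) with \(s\in T_{n}\). The \textbf{height} of a node \(s\ne\varnothing\) is its distance to the leaves that extend it. Thus the node \((n)\) has height \(L-1\) in \(T_{L}\) and height \(n\) in \(T_{\omega}\). A \textbf{subtree} is a non-empty set of nodes closed under initial segments. For a finite subtree \(S\), we let \(S^{+}\) consist of the nodes of \(S\) and all their children.

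Fix a countable group \(\Gamma\) and \(1\le L\le\omega\). Let \(G=G_{L}(\Gamma)\) be the group, under pointwise multiplication, of the functions \(g:T_{L}\to\Gamma\) such that \(g(\varnothing)=1\) and, for each node \(s\) that is not a leaf,
\[
g(s^{\frown}n)=g(s)\qquad\text{for all but finitely many }n.
\]
Let \(\Lambda\) be the set of leaves, and let the row \(\Lambda_{n}\) consist of the leaves that extend \((n)\). An element of \(G\) is determined by its values on \(\Lambda\), so we regard \(G\) as a subgroup of \(X=\Gamma^{\Lambda}\). We set
\[
\I_{L}(\Gamma)=E_{G}^{X}.
\]

For \(\gamma\in\Gamma\), let \(\gamma^{(n)}\in G\) be equal to \(\gamma\) on the nodes that extend \((n)\), including \((n)\) itself, and to \(1\) elsewhere. The map \(\gamma\mapsto\gamma^{(n)}\) embeds \(\Gamma\) into \(G\). For a finite subtree \(S\), put \(V_{S}=\{g\in G: g|_{S^{+}}=1\}\).

A \textbf{word} is a finite string in the letters \(\xi_{1}^{\pm1},\xi_{2}^{\pm1},\ldots\). Its value at a tuple \(\bar h\) of group elements is denoted by \(u(\bar h)\). A word is a \textbf{law} of a group if all of its values in that group are trivial.

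\begin{proposition}
\label{prop:group}
The normal subgroups \(V_{S}\) form a neighborhood basis for a Polish group topology on \(G\), and the inclusion \(G\to X\) is continuous. In particular, \(G\) is non-archimedean and TSI, and \(\I_{L}(\Gamma)\) is Borel. The groups \(G\) and \(\Gamma\) have the same laws.
\end{proposition}

\begin{proof}
The eventually constant sequences in \(\Gamma\) form a countable group. Recording the sequence \((g(s^{\frown}n))_{n}\) for each non-leaf \(s\) identifies \(G\) with a closed subgroup of a countable power of this discrete group. The sets \(V_{S}\) form a basis at the identity for the resulting topology, and evaluation at a leaf is continuous. Finally, \(G\) contains a copy of \(\Gamma\) and is contained in a power of \(\Gamma\).
\end{proof}

Let \(G_{0}\) be the countable subgroup of those \(g\in G\) for which only finitely many nodes have a value different from that of their parent. It contains all the elements \(\gamma^{(n)}\). The sets
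\begin{equation}
\label{eq:Dn}
D_{n}=\{\gamma^{(n)}:\gamma\in\Gamma\setminus\{1\}\}
\end{equation}
form a divergent sequence, since an element of \(G\) is trivial at all but finitely many children of the root.

\subsection{Hidden elements}

An element that is far from the identity in \(G\) may still be brought close to the identity of \(X\) within its \(V_{S}\)-coset. The following notion counts how many times this can be repeated while \(S\) grows.

\begin{definition}
An element \(g\in G\) is \textbf{\(d\)-hidden} from a finite subtree \(S\) if \(g(s)=1\) for all \(s\in S^{+}\) of height less than \(d\).
\end{definition}

This property depends only on the coset \(V_{S}g\) and is preserved by inversion. If \((n)\notin S\), then \(\gamma^{(n)}\) is \(d\)-hidden from \(S\), where \(d\) is the height of \((n)\).

\begin{lemma}
\label{lem:hidden}
Let \(S\subseteq S'\) be finite subtrees, and let \(g\in G_{0}\) be \(d\)-hidden from \(S\), where \(d\ge1\). There is a \(g'\in G_{0}\cap V_{S}g\) that is trivial on the leaves in \(S'\) and is \((d-1)\)-hidden from \(S'\).
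\end{lemma}

\begin{proof}
Let \(g'=g\) on \(S^{+}\), let \(g'=1\) on \(S'\setminus S^{+}\), and give every other node the value of its parent. Then \(g'\in G_{0}\cap V_{S}g\). Since \(d\ge1\), this element is trivial on the leaves in \(S'\).

Suppose \(s\in(S')^{+}\) and \(g'(s)\ne1\). If \(s\in S^{+}\), its height is at least \(d\). Otherwise \(s\notin S'\), so the parent \(t\) of \(s\) lies in \(S'\) and \(g'(t)=g'(s)\ne1\). This forces \(t\in S^{+}\setminus\{\varnothing\}\). Hence \(t\) has height at least \(d\), and \(s\) has height at least \(d-1\).
\end{proof}

\subsection{Approximate equivariance}

Let \(f\) be a Borel reduction of \(\I_{L}(\Gamma)\) to \(E_{H}^{Y}\), and let \(C\) be given by Lemma~\ref{lem:generic}. We assume that
\begin{equation}
\tag{\(*\)}\label{eq:star}
\text{either }L=\omega,\quad\text{or }L=2\text{ and }H\text{ is TSI.}
\end{equation}

As one follows a word along an orbit, different occurrences of the same letter are in general implemented by different elements of \(H\). A law says nothing about such products. The point of the next lemma is that one element per letter is enough, up to a small error.

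\begin{lemma}
\label{lem:equivariance}
Let \(x\in C\), let \(\bar\gamma\in\Gamma^{r}\), let \(\mathcal{U}\) be a finite set of words in \(r\) letters, and let \(W\) be a neighborhood of \(1\) in \(H\). For all sufficiently large \(n\) there is an \(\bar h\in H^{r}\) such that
\[
u(\bar h)f(x)\in Wf\bigl(u(\bar\gamma)^{(n)}x\bigr)\qquad\text{for all }u\in\mathcal{U}.
\]
\end{lemma}

\begin{proof}
We may assume that \(\mathcal{U}\) is closed under initial segments. Put \(M=|\mathcal{U}|\). Choose symmetric open neighborhoods \(\Omega\) and \(\Omega_{0}\) of \(1\) with \(\Omega^{3M}\subseteq W\) and \(\Omega_{0}^{M}\subseteq\Omega\). If \(L=2\), take \(\Omega_{0}\) to be conjugation invariant. By Lemma~\ref{lem:generic}\eqref{it:small}, there are a cylinder \(U\ni x\) and a finite subtree \(S\) such that, with \(V=V_{S}\cap G_{0}\),
\begin{equation}
\label{eq:base}
f(gx')\in\Omega_{0}f(x')\qquad\text{for all }x'\in U\cap C\text{ and }g\in V.
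\end{equation}

Let \(n\ge M\) be so large that \((n)\notin S\) and \(\Lambda_{n}\) misses the support of \(U\). Write \(g_{j}=\gamma_{j}^{(n)}\) and \(g_{u}=u(\bar\gamma)^{(n)}\). All the points \(g_{u}x\) lie in \(U\cap C\). By~\eqref{eq:base} and the symmetry of \(\Omega\),
\begin{equation}
\label{eq:coset}
f(x')\in\Omega f(g_{u}x)\quad\text{and}\quad f(g_{u}x)\in\Omega f(x')\qquad\text{whenever }x'\in Vg_{u}x.
\end{equation}

\emph{The records.} We treat the non-empty words of \(\mathcal{U}\) one per stage, in order of increasing length, so there are \(M-1\) stages. For each \(j\le r\) we keep a record that consists of points \(p_{j},q_{j}\in C\), elements \(k_{j},l_{j}\in H\), a cylinder \(U_{j}\), a finite subtree \(S_{j}\supseteq S\), and a symmetric open neighborhood \(\Omega_{j}\) of \(1\). The records satisfy the following conditions.
\begin{enumerate}[(a)]
\item \(p_{j}\in U_{j}\cap Vx\) and \(q_{j}\in U_{j}\cap Vg_{j}x\), with \(f(p_{j})=k_{j}f(x)\) and \(f(q_{j})=l_{j}f(x)\).
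\item \(f(gx')\in\Omega_{j}f(x')\) for all \(x'\in U_{j}\cap C\) and \(g\in V_{S_{j}}\cap G_{0}\).
\item If \(L=\omega\), then after \(i\) stages the element \(q_{j}p_{j}^{-1}\in G_{0}\) is \((M-i)\)-hidden from \(S_{j}\). If \(L=2\), then \(S_{j}=S\), \(\Omega_{j}=\Omega_{0}\), and \(q_{j}p_{j}^{-1}\) is \(1\)-hidden from \(S\).
\end{enumerate}
Initially \(p_{j}=x\), \(q_{j}=g_{j}x\), \(U_{j}=U\), \(S_{j}=S\), \(\Omega_{j}=\Omega_{0}\), and \(k_{j}=1\), while \(l_{j}\) is any element that takes \(f(x)\) to \(f(g_{j}x)\). Along the way we define elements \(a_{u}\in H\), starting with \(a_{\varnothing}=1\), such that
\begin{equation}
\label{eq:au}
a_{u}f(x)\in\Omega^{2|u|}f(g_{u}x).
\end{equation}

\emph{One stage.} Let \(u=u'\xi_{j}^{\sigma}\), where \(\sigma=\pm1\), be the next word. Only the \(j\)th record will change. Put
\[
(p,k,q,l,g)=
\begin{cases}
(p_{j},k_{j},q_{j},l_{j},g_{u'})&\text{if }\sigma=1,\\
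(q_{j},l_{j},p_{j},k_{j},g_{u})&\text{if }\sigma=-1.
\end{cases}
\]
Since \(V\) is normal in \(G_{0}\), in both cases \(gp\in Vg_{u'}x\) and \(gq\in Vg_{u}x\). Let \(b=a_{u'}k^{-1}\). By~\eqref{eq:au} for \(u'\) and by~\eqref{eq:coset},
\[
bf(p)=a_{u'}f(x)\in\Omega^{2|u'|+1}f(gp).
\]
Choose a symmetric open neighborhood \(\Omega'\subseteq\Omega_{j}\) of \(1\) with
\begin{equation}
\label{eq:conj}
b\,(\Omega')^{M}b^{-1}\subseteq\Omega.
\end{equation}
If \(L=2\), take \(\Omega'=\Omega_{0}\), which works by conjugation invariance.

Apply items~\eqref{it:open} and~\eqref{it:small} of Lemma~\ref{lem:generic} at the point \(p\). We get a cylinder \(U'\) with \(p\in U'\subseteq U_{j}\) and a finite subtree \(S'\supseteq S_{j}\) that contains the support of \(U'\), such that (b) holds for \((U',S',\Omega')\) and
\begin{equation}
\label{eq:near}
bf(x')\in\Omega^{2|u'|+1}f(gx')\qquad\text{for all }x'\in U'\cap C.
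\end{equation}

The element \(t=qp^{-1}\) is at least \(1\)-hidden from \(S_{j}\). Let \(t'\in G_{0}\cap V_{S_{j}}t\) be given by Lemma~\ref{lem:hidden}, and put \(q'=t'p\). As \(t'\) is trivial on the support of \(U'\), we have \(q'\in U'\cap C\). Also \(q'=(t't^{-1})q\) with \(t't^{-1}\in V_{S_{j}}\cap G_{0}\), so (b) provides an \(e\in\Omega_{j}\) with \(f(q')=ef(q)\). Put
\[
l'=el\qquad\text{and}\qquad a_{u}=bl'.
\]
We have \(gq'\in Vg_{u}x\). Hence~\eqref{eq:near} and~\eqref{eq:coset} give
\[
a_{u}f(x)=bf(q')\in\Omega^{2|u'|+1}f(gq')\subseteq\Omega^{2|u|}f(g_{u}x),
\]
which is~\eqref{eq:au}.

Update the record by replacing \(q\), \(l\), \(U_{j}\), and \(\Omega_{j}\) with \(q'\), \(l'\), \(U'\), and \(\Omega'\). If \(L=\omega\), also replace \(S_{j}\) with \(S'\). Conditions (a)--(c) then hold by construction and Lemma~\ref{lem:hidden}. If \(L=2\), keep \(S_{j}=S\). In this case (b) follows from~\eqref{eq:base}, and (c) holds because \(t'\in V_{S}t\).

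\emph{The elements \(h_{j}\).} When all stages are complete, put \(h_{j}=k_{j}^{-1}l_{j}\). Consider again the stage of the word \(u=u'\xi_{j}^{\sigma}\), with its notation. Each later stage either leaves the \(j\)th record alone or multiplies one of \(k_{j}\) and \(l_{j}\) on the left by an element of \(\Omega'\). The elements \(k\) and \(l'\) therefore end up as \(e_{1}k\) and \(e_{2}l'\), where \(e_{1}^{-1}e_{2}\in(\Omega')^{M}\). For either sign, \(h_{j}^{\sigma}=(e_{1}k)^{-1}e_{2}l'\). By~\eqref{eq:conj},
\[
a_{u'}h_{j}^{\sigma}=b\,e_{1}^{-1}e_{2}\,l'\in\Omega\,bl'=\Omega a_{u}.
\]
Induction on the length now gives \(u(\bar h)\in\Omega^{|u|}a_{u}\) for all \(u\in\mathcal{U}\). Together with~\eqref{eq:au}, this yields \(u(\bar h)f(x)\in\Omega^{3|u|}f(g_{u}x)\subseteq Wf(g_{u}x)\).
\end{proof}

\section{Rigidity theorems}
\label{sec:rigidity}

\subsection{Approximating the coefficient group}

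Combining approximate equivariance with separation, we find an approximate copy of \(\Gamma\) acting on a single orbit of \(H\).

\begin{theorem}
\label{thm:approx}
Assume~\eqref{eq:star} and suppose that \(\I_{L}(\Gamma)\) is Borel reducible to \(E_{H}^{Y}\). There are \(y\in Y\) and a neighborhood \(W_{0}\) of \(1\) in \(H\) with the following property. For any \(\bar\gamma\in\Gamma^{r}\), any finite set \(\mathcal{U}\) of words in \(r\) letters, and any neighborhood \(W\) of \(1\), there is an \(\bar h\in H^{r}\) such that for all \(u\in\mathcal{U}\),
\[
u(\bar\gamma)=1\implies u(\bar h)y\in Wy\qquad\text{and}\qquad u(\bar\gamma)\ne1\implies u(\bar h)y\notin W_{0}y.
\]
\end{theorem}

\begin{proof}
Let \(f\) be a reduction. Apply Lemma~\ref{lem:separation} to the sets~\eqref{eq:Dn}. Pick \(x\in U_{*}\cap C\), put \(y=f(x)\), and take a symmetric neighborhood \(W_{0}\) with \(W_{0}^{2}\subseteq W_{*}\). We may assume that \(W\subseteq W_{0}\). Let \(\bar h\) be given by Lemma~\ref{lem:equivariance} for some \(n\ge n_{*}\). The first implication is immediate. If \(u(\bar h)y\in W_{0}y\), then \(f(u(\bar\gamma)^{(n)}x)\in W_{0}^{2}f(x)\subseteq W_{*}f(x)\). So \(u(\bar\gamma)^{(n)}\notin D_{n}\), which means that \(u(\bar\gamma)=1\).
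\end{proof}

\subsection{Free actions}

When the action of \(H\) is free, the point \(y\) can be erased from both implications of Theorem~\ref{thm:approx}. Recall that a \textbf{metric ultrapower} of a TSI group \(H\) is the quotient of \(H^{\N}\) by the sequences that tend to \(1\) along a non-principal ultrafilter.

\begin{corollary}
\label{cor:free}
If \(\I_{2}(\Gamma)\) is Borel reducible to a free action of a TSI group \(H\), then \(\Gamma\) embeds into a metric ultrapower of \(H\). In particular, \(\I_{2}(\Z/2\Z)\) is generated by an abelian Polish group but does not reduce to a free flow of any Banach space.
\end{corollary}

\begin{proof}
Enumerate \(\Gamma\) as \(\gamma_{1},\gamma_{2},\ldots\), allowing repetitions. For each \(m\), apply Theorem~\ref{thm:approx} to \((\gamma_{1},\ldots,\gamma_{m})\), the words \(\xi_{i}\) and \(\xi_{i}\xi_{j}\xi_{k}^{-1}\) with \(i,j,k\le m\), and the ball \(W\) of radius \(1/m\). Call the resulting tuple \(\bar h^{m}\). Sending \(\gamma_{i}\) to the class of \((h_{i}^{m})_{m}\) defines an injective homomorphism. For the last assertion, note that a metric ultrapower of a Banach space is torsion-free.
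\end{proof}

\subsection{Group laws}

The relation \(\I_{1}(\Gamma)\) is eventual equality on \(\Gamma^{\N}\). It is hyperfinite and so reduces to a free \(\R\)-flow. The following result~\cite[Theorem~2.6]{Slutsky} therefore shows that a single limit retains nothing of \(\Gamma\).

\begin{theorem-nn}[Slutsky]
If \(E\) is the orbit equivalence relation of a free Borel \(\R\)-flow, then every Polish group that is neither discrete nor compact has a free Borel action with the orbit equivalence relation \(E\).
\end{theorem-nn}

Iterating the limit changes the picture, and we arrive at the main theorem.

\begin{theorem}
\label{thm:laws}
Let \(\Gamma\) be a countable group and let \(H\) be a Polish group. Suppose that \(\I_{\omega}(\Gamma)\) is classifiable by \(H\), or that \(H\) is TSI and \(\I_{2}(\Gamma)\) is classifiable by \(H\). Then every law of \(H\) is a law of \(\Gamma\). In fact, there is a neighborhood \(W_{0}\) of \(1\) in \(H\) such that every word whose values in \(H\) all lie in \(W_{0}\) is a law of \(\Gamma\).
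\end{theorem}

\begin{proof}
Take \(y\) and \(W_{0}\) from Theorem~\ref{thm:approx}. If \(u(\bar\gamma)\ne1\) for some tuple \(\bar\gamma\) in \(\Gamma\), then there is an \(\bar h\) with \(u(\bar h)y\notin W_{0}y\). Hence \(u(\bar h)\notin W_{0}\).
\end{proof}

A \textbf{variety} is the class of all groups that satisfy a given set of laws.

\begin{corollary}
Let \(\mathcal{V}\) and \(\mathcal{W}\) be varieties, and let \(\Gamma\) be the free group of \(\mathcal{V}\) of countably infinite rank. The following are equivalent.
\begin{enumerate}
\item \(\mathcal{V}\subseteq\mathcal{W}\).
\item Every orbit equivalence relation of a Polish group in \(\mathcal{V}\) is classifiable by a Polish group in \(\mathcal{W}\).
\item The Borel equivalence relation \(\I_{\omega}(\Gamma)\) is classifiable by a Polish group in \(\mathcal{W}\).
\end{enumerate}
\end{corollary}

\begin{proof}
The first item trivially implies the second. The second implies the third because \(G_{\omega}(\Gamma)\in\mathcal{V}\) by Proposition~\ref{prop:group}. If the third holds, Theorem~\ref{thm:laws} gives \(\Gamma\in\mathcal{W}\), and \(\Gamma\) generates \(\mathcal{V}\).
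\end{proof}

In particular, the hierarchies by nilpotency class and by derived length are strict. We single out the two extreme cases.

\begin{corollary}
\leavevmode
\begin{enumerate}
\item Let \(Q_{8}\) be the quaternion group. The relation \(\I_{2}(Q_{8})\) is generated by a free action of a non-archimedean TSI group that is nilpotent of class \(2\), and it is not classifiable by any abelian Polish group.
\item Let \(\mathbb{F}_{2}\) be the free group of rank \(2\). The relation \(\I_{\omega}(\mathbb{F}_{2})\) is generated by a free action of a non-archimedean TSI group. It is not classifiable by any Polish group that satisfies a non-trivial law, nor by any countable product of such groups.
\end{enumerate}
\end{corollary}

\begin{proof}
The first item follows from Proposition~\ref{prop:group} and Theorem~\ref{thm:laws}, since abelian Polish groups are TSI. For the second, recall that \(\mathbb{F}_{2}\) satisfies no non-trivial law. A finite product of groups with non-trivial laws has one as well, namely an iterated commutator of these laws written in disjoint sets of letters. So in a countable product of such groups, each neighborhood of \(1\) contains all the values of some non-trivial word.
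\end{proof}

We conclude with finite groups, for which both of our necessary conditions turn out to be sufficient.

\begin{corollary}
Let \(\Gamma\) and \(\Delta\) be finite groups.
\begin{enumerate}
\item \(\I_{2}(\Gamma)\) is classifiable by \(G_{2}(\Delta)\) if and only if \(\Gamma\) is a quotient of a subgroup of a finite power of \(\Delta\).
\item \(\I_{2}(\Gamma)\) is Borel reducible to \(\I_{2}(\Delta)\) if and only if \(\Gamma\) embeds into a finite power of \(\Delta\).
\end{enumerate}
\end{corollary}

\begin{proof}
Interleaving rows identifies \(G_{2}(\Delta^{k})\) with \(G_{2}(\Delta)\), and \(\I_{2}(\Delta^{k})\) with \(\I_{2}(\Delta)\). If \(\Delta'\le\Delta^{k}\), then the inclusion of arrays reduces \(\I_{2}(\Delta')\) to \(\I_{2}(\Delta^{k})\). Moreover, \(G_{2}(\Delta')\) is closed in \(G_{2}(\Delta^{k})\) and maps continuously onto \(G_{2}(\Gamma)\) for any quotient \(\Gamma\) of \(\Delta'\). Pulling the action of \(G_{2}(\Gamma)\) back and inducing, we see that both conditions are sufficient.

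Suppose \(\I_{2}(\Gamma)\) is classifiable by \(G_{2}(\Delta)\). By Theorem~\ref{thm:laws}, \(\Gamma\) satisfies the laws of \(\Delta\). It is therefore a quotient of the free group of rank \(r=|\Gamma|\) in the variety generated by \(\Delta\), and that group is a subgroup of \(\Delta^{\Delta^{r}}\).

Finally, suppose \(\I_{2}(\Gamma)\) reduces to \(\I_{2}(\Delta)\), which is generated by a free action of \(H=G_{2}(\Delta)\). Choose \(S\) with \(V_{S}\subseteq W_{0}\). Apply Theorem~\ref{thm:approx} to an enumeration \(\bar\gamma\) of \(\Gamma\), the words \(\xi_{i}\) and \(\xi_{i}\xi_{j}\xi_{k}^{-1}\), and \(W=V_{S}\). The map \(\gamma_{i}\mapsto h_{i}V_{S}\) embeds \(\Gamma\) into \(H/V_{S}\le\Delta^{S^{+}}\). As \(\Gamma\) is finite, finitely many coordinates suffice.
\end{proof}

\end{document}
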